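\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Nm}{Nm}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Ci}{\mathbb C_\infty}
\newcommand{\tpi}{\widetilde\pi}
\newcommand{\ok}{\overline k}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
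\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}

\title[An Eisenstein symbol for Drinfeld modular curves]{An Eisenstein Symbol for Drinfeld Modular Curves and Applications to Special $L$--Values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Class formulas in characteristic $p$ express special $L$--values through logarithms of algebraic points on $t$--modules. We give a modular construction of such points. For every $m\geq0$, we prove that the Eichler integrals of Eisenstein series of weight $m+2$ exponentiate to algebraic sections of the Carlitz twist of the $m$--th symmetric power of the universal rank two Drinfeld module. This is an analogue of Beilinson's Eisenstein symbol. The first application is a Kronecker limit formula for non-critical Hecke $L$--values of imaginary quadratic function fields, in all weights. The second is a theory of elliptic Taelman units. Their regulator is an equivariant $L$--value, and their index is given by Taelman's class module.
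\end{abstract}

\maketitle

\section{Introduction}

\subsection{The modular data}\label{S:data}
Put $A=\Fq[\theta]$, $k=\Fq(\theta)$ and $k_\infty=\Fq((1/\theta))$, with $|\theta|=q$. Write $\Ci$ for a completed algebraic closure of $k_\infty$ and $\ok$ for the algebraic closure of $k$ in it. Let $C$ be the Carlitz module, $\tpi$ its period, and $e(x)=\exp_C(\tpi x)$. Fix a monic, non-constant $N\in A$. The field $k_N=k(e(1/N))$ has ring of integers $\cO_N$ and automorphisms $\sigma_c:e(1/N)\mapsto e(c/N)$, for $c\in(A/N)^\times$.

For $z\in\Omega=\Ci\setminus k_\infty$, let $E_z$ be the Drinfeld module $\theta+g(z)\tau+\Delta(z)\tau^2$ with lattice $\tpi(Az+A)$. For $\xi\in\Xi:=(N^{-1}A/A)^2\setminus\{0\}$, let $x_\xi(z)=\exp_{E_z}(\tpi(\xi_1z+\xi_2))$. We will use the following standard facts. (See \cite{Dri,Gek86,Gek88}.)

Put $|z|_{\rm im}=\inf_{x\in k_\infty}|z-x|$. Every $\GL_2(A)$--orbit in $\Omega$ meets $\cF=\{z:|z|=|z|_{\rm im}\geq1\}$. On $\cF$, the functions $g$ and $\Delta$ are bounded, while $\log|e(z)|$ and $-\log|\Delta(z)|$ have exact order of magnitude $|z|$ as $|z|\to\infty$. We say that $f$ has \emph{moderate growth} if $|f(z)|\leq q^{O(|z|)}$ on $\cF$. The functions $x_\xi^{\pm1}$ have this property.

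The curve $\Gamma(N)\backslash\Omega$ has a model $\cY=\operatorname{Spec}\cR$ over $\ok$, which is a connected component of the fine moduli scheme of level $N$. The $\ok$--algebra $\cR$ is generated by the ratios $x_\xi/x_{\xi'}$. The universal Drinfeld module $\mathbf E$ over $\cR$ is $E_z$, rescaled so that $x_{(0,1/N)}$ becomes $1$. A $\Gamma(N)$--invariant holomorphic function lies in $\cR\otimes_{\ok}\Ci$ if and only if all its $\GL_2(A)$--translates have moderate growth.

\subsection{Carlitz twists of symmetric powers}
Fix $m\geq0$. Let $E=\theta+g\tau+\Delta\tau^2$ be a Drinfeld module over an $A$--algebra $R$, with $\Delta\in R^\times$. Its $t$--motive $M=R\{\tau\}$ has the $R[t]$--basis $m_0=1$, $m_1=\tau$, and
\[\tau m_0=m_1,\qquad\tau m_1=\Delta^{-1}\big((t-\theta)m_0-gm_1\big).\]
Let $M^{[m]}$ be the module of symmetric tensors in $M^{\otimes m}$, on which $\tau$ acts as $(t-\theta)\tau^{\otimes m}$. It has the $R[t]$--basis $\mu_0,\dots,\mu_m$, where $\mu_i$ is the sum of all tensors with $i$ factors $m_0$ and $m-i$ factors $m_1$.

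\begin{lemma}
The $t^j\mu_i$ with $0\leq j\leq i\leq m$ form an $R\{\tau\}$--basis of $M^{[m]}$.
\end{lemma}
\begin{proof}
Give $m_0,m_1,t$ the weights $0,1,2$. Up to terms of lower weight, $\tau(t^j\mu_i)$ equals $\Delta^{i-m}t^{j+m-i+1}\mu_{m-i}$. So the leading terms of the $\tau^n(t^j\mu_i)$, for $n\geq0$ and $j\leq i$, run exactly once through all monomials $t^{j'}\mu_{i'}$, with unit coefficients.
\end{proof}

\begin{definition}
Let $E^{[m]}=\operatorname{Hom}_{R\{\tau\}}(M^{[m]},-)$ be the abelian $t$--module with motive $M^{[m]}$. Its \emph{coordinates} are the values at the basis above.
\end{definition}

Thus $E^{[m]}=(\operatorname{Sym}^mE)\otimes C$ has rank $m+1$ and dimension $(m+1)(m+2)/2$. It is covariant for isogenies. We have $E^{[0]}=C$, and $E^{[1]}$ is the Carlitz twist $E(1)$ of Green and Popescu \cite{GP}.

Put $B=\Ci[t]/(t-\theta)^{m+1}$, and let $W$ be the $B$--module of forms of degree $m$ in two variables $X,Y$. Put
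\[\eta_z=X-zY,\qquad\cN_z=\sum_{i=0}^mB\cdot(t-\theta)^{i+1}\eta_z^{m-i}Y^i\subseteq W.\]
In \S\ref{S:exp} we construct a natural isomorphism $\partial_z:W/\cN_z\simeq\Lie E_z^{[m]}$. Setting $t=\theta$ then defines a map
\[\reg:\Lie E_z^{[m]}\longrightarrow\Ci[X,Y].\]

\subsection{Eichler integrals and special $L$--values}\label{S:series}
Taylor expansion gives a ring morphism $k_\infty\to B$, $x\mapsto x(t)$, which sends $\theta$ to $t$ and satisfies $x(t)\equiv x\bmod(t-\theta)$. It extends uniquely, with this congruence, to the separable extension $k_\infty(\tpi)\supseteq k_N$. For $\lambda=(a,b)\in k^2\setminus\{0\}$, put $\lambda(z)=a(t)z+b(t)$ and
\[Q_\lambda(z)=\begin{cases}
\displaystyle-\sum_{i+j=m}\frac{\eta_z^i\,(-Y)^j}{\lambda(z)^{i+1}a(t)^{j+1}}&\text{if }a\neq0,\\[3ex]
\displaystyle\frac z{b(t)^{m+2}}\sum_{i+j=m}\eta_z^iX^j&\text{if }a=0.
\end{cases}\]
For $\xi\in\Xi$, the series
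\[I_\xi(z)=\sum_{\lambda\in\xi+A^2}Q_\lambda(z)\in W\]
plays the role of the Eichler integral of $\sum(az+b)^{-m-2}$.

For $x\in N^{-1}A/A$ and $n\geq1$, let $h_n(x)=\tpi^{-n}\sum_{0\neq a\in x+A}a^{-n}$. Expanding the identity $\tpi/e(y)=\sum_{a\in A}(y+a)^{-1}$ at $y=x$ gives
\begin{equation}\label{E:h}
h_n(x)\in k_N,\qquad\sigma_ch_n(x)=h_n(cx).
\end{equation}
Fix a common denominator $d_m\in A\setminus\{0\}$ of the $h_{m+2}(x)$ with $x\neq0$ and of the products $h_i(x)h_j(y)$ with $i+j=m+2$.

\begin{definition}
For $\kappa\in d_m\cO_N$ and $\xi\in\Xi$, put
\[\cL_{\kappa,\xi}(z)=\sum_{c\in(A/N)^\times}\Big(\frac{\sigma_c\kappa}{\tpi^{m+2}}\Big)(t)\cdot I_{c\xi}(z),\qquad
\ell_{\kappa,\xi}(z)=\partial_z\cL_{\kappa,\xi}(z)\in\Lie E_z^{[m]}.\]
\end{definition}

For $i,j\geq1$ and $z,w\in\Omega$, the \emph{Eisenstein--Kronecker series} is
\[K_{i,j}(\xi;z,w)=\sum_{(a,b)\in\xi+A^2}\frac1{(az+b)^i(aw+b)^j}.\]
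Let $F\subset\Ci$ be a separable quadratic extension of $k$ in which $\infty$ does not split, with conjugation $x\mapsto\bar x$. By a \emph{Hecke character of type $(i,j)$} modulo $N$ we mean a $\ok^\times$--valued character $\psi$ of the group of fractional $\cO_F$--ideals prime to $N$, such that $\psi(x\cO_F)=x^i\bar x^j$ whenever $x\equiv1\bmod N$. Its $L$--value is
\[L(\psi)=\sum_{\fa\subseteq\cO_F,\ (\fa,N)=1}\psi(\fa)^{-1}.\]

Let $F_N$ be the ray class field of $F$ modulo $N$ in which $\infty$ splits completely. Put $K=F_Nk_N$, $G=\Gal(K/F)$ and $D=\Gal(K/F_N)$. Then $D$ is the decomposition group of $\infty$. It acts on $C[N]$ through an injective character $\chi:D\to\Fq^\times$. We write $e_\chi$ for the idempotent of $\chi$, and $V^\chi=e_\chi V$. If $S$ is the set of primes dividing $N$, the equivariant special value of \cite{GP} for the Carlitz module is
\[\Theta:=\Theta^C_{K/F,S}(0)=\sum_{(\fa,N)=1}\frac{\sigma_\fa}{\Nm\fa}\in k_\infty[G]^\times.\]
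Here $\sigma_\fa$ is the Artin symbol and $\Nm\fa$ is the monic generator of the norm of $\fa$. Finally, put $K_\infty=K\otimes_kk_\infty$, and let
\[U=\{x\in K_\infty:\exp_C(x)\in\cO_K\},\qquad H=\frac{C(K_\infty)}{C(\cO_K)+\exp_C(K_\infty)}\]
be Taelman's unit module and class module. For a finite $A$--module $V$, let $|V|$ be the monic generator of its Fitting ideal.

\subsection{Main results}
Taelman's class formula \cite{T12} and its extensions \cite{Fang,ANT,GP,CGL} equate $L$--values with regulators of lattices of units. The best known explicit units come from the work of Anderson and Thakur \cite{AT} and from log-algebraicity \cite{And96,ATa,ATR}. Over number fields there is a second source, which is modular. It includes the Siegel and elliptic units, Bloch's elements in $K_2$ of elliptic curves \cite{Blo}, and in general Beilinson's Eisenstein symbol \cite{Bei}. Our main theorem supplies this source for $t$--modules.

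\begin{theorem}[the Eisenstein symbol]\label{T:Eis}
Let $m\geq0$, $\xi\in\Xi$ and $\kappa\in d_m\cO_N$. There is an algebraic section $\Eis_{\kappa,\xi}\in\mathbf E^{[m]}(\cR)$, defined over $\ok$, such that
\[\Eis_{\kappa,\xi}(z)=\Exp_{E_z^{[m]}}\big(\ell_{\kappa,\xi}(z)\big)\qquad\text{for all }z\in\Omega.\]
The $A$--module generated by these sections has rank at least the number of cusps of $\cY$.
\end{theorem}

Consequently, every rank two Drinfeld module $E$ over $\ok$ carries algebraic points on all the $E^{[m]}$ whose logarithms are explicit lattice sums. The first application is an analogue of Kronecker's second limit formula and of Deninger's theorem \cite{Den}.

\begin{theorem}[Kronecker limit formula]\label{T:KLF}${}$
\begin{enumerate}
\item For all $z,w\in\Omega$, the difference $\reg\ell_{\kappa,\xi}(z)-\reg\ell_{\kappa,\xi}(w)$ equals
\[\frac{z-w}{\tpi^{m+2}}\sum_{c\in(A/N)^\times}\sigma_c(\kappa)\sum_{i+j=m}K_{i+1,j+1}(c\xi;z,w)\,\eta_z^i\eta_w^j.\]
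\item Let $\psi$ be a Hecke character of type $(i,j)$, with $i,j\geq1$, and let $m=i+j-2$. Let $\varpi$ be a nonzero period of a rank two Drinfeld module over $\ok$ with complex multiplication by $F$. Then
\[L(\psi)=\tpi^{\,j}\varpi^{i-j}\Lambda_1+\tpi^{\,i}\varpi^{j-i}\Lambda_2.\]
Here $\Lambda_1,\Lambda_2$ are $\ok$--linear combinations of coordinates, in models over $\ok$, of the logarithms $\ell_{\kappa,\xi}(z)$ of the algebraic points $\Eis_{\kappa,\xi}(z)$, with $z\in F\setminus k$.
\end{enumerate}
\end{theorem}

For $m=0$ we obtain an integral statement, modelled on the index formulas of Ramachandra \cite{Ram} and Robert \cite{Rob}. If $q=2$, assume here that $\theta^2+\theta$ divides $N$. We may then take $d_0=N^2$. Indeed, for $x\neq0$ we have $h_1(x)=1/e(x)$ and $h_2(x)=1/e(x)^2$, and $N/e(x)$ is integral. Also, $h_1(0)$ is $0$ if $q>2$ and $1/(\theta^2+\theta)$ if $q=2$.

Write $\cO_F=A[w_0]$ and $\delta_F=w_0-\bar w_0$. Define $\pr:F_\infty\to k_\infty$ by $\pr(x)=(x-\bar x)/\delta_F$. For an ideal $\fb\subseteq\cO_F$ prime to $N$, choose $w_1,w_2$ and $\xi_\fb=(\xi_1,\xi_2)$ with
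\begin{equation}\label{E:basis}
N\fb^{-1}=Aw_1+Aw_2,\quad w_1\bar w_2-\bar w_1w_2=\frac{N^2\delta_F}{\Nm\fb},\quad1=\xi_1w_1+\xi_2w_2.
\end{equation}
Put $z_\fb=w_1/w_2$ and $\varepsilon_\kappa(\fb)=\Eis_{\kappa,\xi_\fb}(z_\fb)$. Let $\iota:K_\infty\to\Ci$ be induced by $K\subset\Ci$.

\begin{theorem}[elliptic Taelman units]\label{T:units}${}$
\begin{enumerate}
\item The $\varepsilon_\kappa(\fb)$ are independent of the choice of $w_1,w_2$ and lie in $\exp_C(U^\chi)\subseteq\cO_K$. We have $\sigma_\fc\varepsilon_\kappa(\fb)=\varepsilon_{\sigma_\fc\kappa}(\fb\fc)$ for all $\fc\subseteq\cO_F$ prime to $N$.
\item If $\ell\in U^\chi$ and $\exp_C(\ell)=\varepsilon_\kappa(\cO_F)$, then
\[\sum_{\sigma\in G}\pr\Big(\frac{\iota(\sigma\ell)}\tpi\Big)\sigma^{-1}
=\#D\cdot\frac{N^2}{\tpi^2}\Big(\sum_c\sigma_c(\kappa)\,\sigma_{c\cO_F}^{-1}\Big)e_\chi\Theta,\]
where $c$ runs over monic representatives of $(A/N)^\times$.
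\item Let $U_{\rm ell}\subseteq U^\chi$ be the preimage under $\exp_C$ of the $A$--module generated by all the $\varepsilon_\kappa(\fb)$. Then $U^\chi/U_{\rm ell}$ is finite and, up to a unit of $A[1/N]$,
\[|U^\chi/U_{\rm ell}|=|H^\chi|\cdot|C(\cO_K/N)^\chi|.\]
\end{enumerate}
\end{theorem}

\begin{remark}
The summation of rational functions over a lattice in \S\ref{S:Eichler} follows Sczech \cite{Scz}. A function field analogue of the transformation law of $\log\eta$ was studied by Hamahata \cite{Ham}. Using a Hecke operator to isolate Eisenstein classes is the idea of Manin and Drinfeld. The new point is that the exponentials are algebraic, which we have not found in the literature even for $m=0$. The Kronecker limit formulas in \cite{Wei} and its references concern complex valued $L$--functions. Gezmi\c s and Green \cite{GG} give a different link between Goss $L$--values and modular objects, through an algebraic Mellin transform.
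\end{remark}

\begin{remark}
For $m>0$ we prove no integrality statement or index formula. Our Hecke characters have no sign character at $\infty$, and Theorem \ref{T:units} concerns only the $\chi$--component. This is the component in which the units have rank one modulo periods.
\end{remark}

In \S\ref{S:exp} we compute the exponential of $E_z^{[m]}$ and bound it near the cusps. In \S\ref{S:Eichler} we determine the periods of the Eichler integrals and their Hecke relation. The three theorems are proved in \S\ref{S:main}.

\section{The Exponential Map and Its Growth}\label{S:exp}

Write $\exp_{E_z}(x)=\sum\alpha_nx^{q^n}$. For a period $y$ of $E_z$, consider the Anderson generating function
\[f_y(t)=\sum_{n\geq0}\frac{\alpha_ny^{q^n}}{t-\theta^{q^n}}.\]
It is meromorphic on $\Ci$ and equals $-\sum_j\exp_{E_z}(y/\theta^{j+1})t^j$ near $t=0$. Let $\omega$ be the analogous function for $C$ and $\tpi$. Let $f^{(n)}$ be obtained from $f$ by raising coefficients to the power $q^n$. We recall (see \cite[\S4.2]{Pel}) that $f_{ay}=a(t)f_y$ for $a\in A$, and that
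\begin{gather}
(t-\theta)f_y=gf_y^{(1)}+\Delta f_y^{(2)},\qquad(t-\theta)\omega=\omega^{(1)},\label{E:diff}\\
f_{\tpi z}f_{\tpi}^{(1)}-f_{\tpi}f_{\tpi z}^{(1)}=c_z\,\omega,\qquad\text{where }c_z^{q-1}=-\Delta^{-1}.\label{E:Leg}
\end{gather}

Identify $X$ with $\tpi z$ and $Y$ with $\tpi$. Put $\langle m_0,y\rangle=f_y$ and $\langle m_1,y\rangle=f_y^{(1)}$. Symmetric tensors pair with forms of degree $m$. We multiply the resulting pairing by $\omega$ and denote it by $\langle\mu,v\rangle$, for $\mu\in M^{[m]}$. It is $\Ci[t]$--bilinear, and \eqref{E:diff} gives $\langle\tau\mu,v^{(1)}\rangle=\langle\mu,v\rangle^{(1)}$. If $v$ has polynomial coefficients, the only poles of $\langle\mu,v\rangle$ are the $\theta^{q^n}$ with $n\geq0$. They have order at most $m+1$. For $v\in W$, we may therefore define
\[(\partial_zv)(\mu)=\Res_{t=\theta}\langle\mu,v\rangle\,dt.\]
This linear form kills $\tau M^{[m]}$, so it is an element of $\Lie E_z^{[m]}$. We norm $B$ by the maximum of the coefficients in powers of $t-\theta$. Then $\|x(t)\|=|x|$ for $x\in k_\infty$.

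\begin{lemma}\label{L:growth}
Let $z$ range over $\cF$, or over an affinoid subset of $\Omega$. Let $x_n=x_n(z)\geq0$ be such that $x_0,x_1$ are bounded and
\[x_n\leq q^{-q^n}\max\big(c\,x_{n-1}^q,\ |\Delta(z)|\,x_{n-2}^{q^2}\big)\qquad(n\geq2)\]
for a constant $c$. Fix $\rho\geq1$. Then, uniformly in $n$ and $z$,
\[x_n\rho^{q^n}=O(1),\qquad x_n(\rho|z|)^{q^n}\leq q^{O(|z|)}.\]
Moreover, $x_n\rho^{q^n}\to0$ as $n\to\infty$, uniformly in $z$.
\end{lemma}
\begin{proof}
Let $n_0\geq0$ be the largest integer with $q^{n_0+1}\leq-\log_q|\Delta|$, and let $n_0=0$ if there is none. Then $n_0=\log_q|z|+O(1)$. Put
\[s(n)=\min\big(n,(n+n_0)/2\big),\qquad y_n=q^{-n}\log_qx_n+s(n).\]
Let $n\geq2$. We always have $s(n)-s(n-1)\leq1$. If $n\geq n_0+2$, then $s(n)-s(n-2)=1$. Otherwise, $s(n)-s(n-2)\leq2$ and $q^{-n}\log_q|\Delta|\leq-1$. In both cases,
\[y_n\leq\max(y_{n-1},y_{n-2})+O(q^{-n}).\]
So $\log_qx_n\leq q^n(O(1)-s(n))$. The assertions follow, since $s(n)\geq n/2$ and $q^n(n_0-s(n)+O(1))\leq O(q^{n_0})$.
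\end{proof}

For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in{\rm M}_2(A)$ with $\det\gamma\neq0$, let $\gamma^*$ be the substitution
\[X\mapsto a(t)X+b(t)Y,\qquad Y\mapsto c(t)X+d(t)Y.\]
Let $\varphi_\gamma:E_{\gamma z}\to E_z$ be the isogeny induced by multiplication by $cz+d$. Part (2) below is a form of Anderson's description of the exponential by residues \cite{And86}.

\begin{proposition}\label{P:exp}${}$
\begin{enumerate}
\item The map $\partial_z$ is surjective with kernel $\cN_z$, and $\varphi_\gamma\circ\partial_{\gamma z}=\partial_z\circ\gamma^*$.
\item For $v\in W$ and $\mu\in M^{[m]}$,
\[\Exp(\partial_zv)(\mu)=\sum_{n\geq0}\Res_{t=\theta^{q^n}}\langle\mu,v^{(n)}\rangle\,dt.\]
\item If $v$ has coefficients in $\Fq[t]$, then $\Exp(\partial_zv)=0$.
\item Let $v(z)=\sum_iv_i(z)X^{m-i}Y^i$ be holomorphic on $\Omega$, with $\|v_i(z)\|=O(|z|^{i+1})$ on $\cF$. Then the coordinates of $\Exp(\partial_zv(z))$ are holomorphic and have moderate growth.
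\end{enumerate}
\end{proposition}
\begin{proof}
(1) Put $\widehat B=\Ci[[t-\theta]]$. Since $\Res_\theta f_y=y$, the module $M\otimes\widehat B$ pairs integrally with $\widehat B\eta_z+\widehat B(t-\theta)Y$. By \eqref{E:Leg}, this pairing is perfect. Hence $M^{[m]}\otimes\widehat B$ is dual to the span of the $(t-\theta)^{i+1}\eta_z^{m-i}Y^i$, and $\ker\partial_z=\cN_z$. Surjectivity follows by counting dimensions. The compatibility with isogenies follows from the expansion of $f_y$ at $t=0$.

(2), (4) We first estimate the series. Let $x_n(f)$ be the supremum of $|(t-\theta^{q^n})f|$ on the disc $|t-\theta^{q^n}|\leq1$. Clearly $x_n(f_y)\leq\sup_j|\alpha_jy^{q^j}|$. Since
\[(\theta^{q^n}-\theta)\alpha_n=g\alpha_{n-1}^q+\Delta\alpha_{n-2}^{q^2},\]
Lemma \ref{L:growth} applies to $|\alpha_n|$. It gives
\[x_n(f_{\tpi z})\leq q^{O(|z|)},\qquad x_n(f_{\tpi})=O(1).\]
By \eqref{E:diff}, the lemma now applies to $x_n(f_{\tpi})$ and $x_n(\omega)$ as well. For each fixed $\rho$, we obtain
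\[x_n(f_{\tpi})(\rho|z|)^{q^n}\leq q^{O(|z|)},\qquad x_n(\omega)(\rho|z|)^{q^n}\leq q^{O(|z|)}.\]
The same bounds hold with $f_y^{(1)}$ in place of $f_y$. Indeed, $x_n(f_y^{(1)})=x_{n-1}(f_y)^q$ for $n\geq1$, and $x_0(f_y^{(1)})\leq\sup_j|\alpha_jy^{q^j}|^q$.

If $\mu$ is a coordinate, then $\langle\mu,v^{(n)}\rangle$ is a sum of products of the following shape: $t^jv_i^{(n)}\omega$, times $i$ factors $f_{\tpi}$ or $f_{\tpi}^{(1)}$, times $m-i$ factors $f_{\tpi z}$ or $f_{\tpi z}^{(1)}$. On our disc, $|t^jv_i^{(n)}|\leq(\rho|z|)^{(i+1)q^n}$ for a suitable $\rho$. This is absorbed by $\omega$ and the $i$ factors attached to $\tpi$. So all the residues are at most $q^{O(|z|)}$, uniformly in $n$. They tend to $0$ uniformly on affinoids, because of the factor $\omega$. Hence the series is holomorphic and has moderate growth.

Call its sum $\epsilon(v)(\mu)$. We have
\[\epsilon(v)(\tau\mu)=\epsilon(v)(\mu)^q,\qquad\epsilon(tv)(\mu)=\epsilon(v)(t\mu).\]
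So $\epsilon:W\to E_z^{[m]}(\Ci)$ is an $\Fq$--linear power series which commutes with $t$ and has linear term $\partial_z$. Suppose that $\epsilon\neq\Exp\circ\,\partial_z$. The lowest coefficient of the difference, say of degree $q^n$ with $n\geq1$, intertwines two operators whose only eigenvalues are $\theta^{q^n}$ and $\theta$. This is impossible.

(3) In this case $v^{(n)}=v$, so (2) is the sum of all residues of $\langle\mu,v\rangle$. The Gauss norms of $f_y$, $f_y^{(1)}$ and of each $\omega^{(n)}$ on $|t|=r$ are bounded as $r\to\infty$. Since $\omega^{(n)}=(t-\theta)\cdots(t-\theta^{q^{n-1}})\omega$, the norm of $\omega$ decays faster than any power of $r$. The same is then true of $\langle\mu,v\rangle$, so its residues sum to zero.
\end{proof}

\section{Eichler Integrals and Their Periods}\label{S:Eichler}

In this section, $z$ and $w$ may be any elements of $B$ whose values at $t=\theta$ lie in $\Omega$. A matrix $\gamma$ acts on them through $\gamma(t)$. For $\lambda=(a,b)\neq0$, we have
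\[\|\lambda(z)^{-1}\|=O\big(\max(|a|,|b|)^{-1}\big),\]
uniformly on affinoids. So the series $I_\xi$ converges and is holomorphic on $\Omega$.

For $z\in\cF$ we have $\|\lambda(z)\|=|az+b|=\max(|az|,|b|)$. If $a\neq0$, it follows that $\|Q_\lambda(z)\|\leq|a|^{-m-2}|z|^{-1}$. Therefore, on $\cF$,
\begin{equation}\label{E:cusp}
\cL_{\kappa,\xi}(z)=r_{\kappa,\xi}(t)\cdot z\sum_{i+j=m}\eta_z^iX^j+O(|z|^{-1}),
\end{equation}
where $r_{\kappa,\xi}=\operatorname{Tr}_{k_N/k}(\kappa h_{m+2}(\xi_2))\in A$ if $\xi_1=0$, and $r_{\kappa,\xi}=0$ otherwise.

Put $V_\lambda(z)=\eta_z/\lambda(z)$. This also makes sense at each point of $\mathbb P^1(k)$ other than $-b/a$, with $V_\lambda(\infty)=-Y/a(t)$. Define
\begin{equation}\label{E:R}
R_\lambda(z,w)=\frac{V_\lambda(w)^{m+1}-V_\lambda(z)^{m+1}}{a(t)X+b(t)Y}
=(z-w)\sum_{i+j=m}\frac{\eta_z^i\,\eta_w^j}{\lambda(z)^{i+1}\lambda(w)^{j+1}}.
\end{equation}
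Let $o_\lambda=\infty$ if $a\neq0$, and $o_\lambda=0$ if $a=0$. Then $Q_\lambda(z)=R_\lambda(z,o_\lambda)$. From the first expression in \eqref{E:R} and the identity $\gamma^*V_\lambda(\gamma(t)z)=\det\gamma(t)\cdot V_{\lambda\gamma}(z)$, we get
\begin{gather}
I_\xi(z)-I_\xi(w)=\sum_{\lambda\in\xi+A^2}R_\lambda(z,w),\label{E:difference}\\
\gamma^*Q_\lambda(\gamma(t)z)=\det\gamma(t)^{m+1}\big(Q_{\lambda\gamma}(z)+R_{\lambda\gamma}(o_{\lambda\gamma},\gamma^{-1}o_\lambda)\big).\label{E:Q}
\end{gather}

Fix a monic prime $P\equiv1\bmod N$. Let $\mathcal H$ consist of the matrix $\left(\begin{smallmatrix}P&0\\0&1\end{smallmatrix}\right)$ and the matrices $\left(\begin{smallmatrix}1&h\\0&P\end{smallmatrix}\right)$, where $h\in NA$ runs over representatives of $A/P$.

\begin{proposition}\label{P:periods}
Let $z\in\Omega$.
\begin{enumerate}
\item If $z'\in B$ and $z'\equiv z\bmod(t-\theta)$, then $\cL_{\kappa,\xi}(z')\equiv\cL_{\kappa,\xi}(z)\bmod\cN_z$.
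\item For $\gamma\in\GL_2(A)$, the form
\[\gamma^*\cL_{\kappa,\xi}(\gamma(t)z)-(\det\gamma)^{m+1}\cL_{\kappa,\xi\gamma}(z)\]
has coefficients in $\Fq[t]$.
\item The form
\[\sum_{\gamma\in\mathcal H}\gamma^*\cL_{\kappa,\xi}(\gamma(t)z)-P(t)^{m+1}\cL_{\kappa,\xi}(z)\]
has coefficients in $P(t)^{-1}\Fq[t]$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) We have $\eta_{z'}\in\eta_z+B(t-\theta)Y$, so every $R_\lambda(z',z)$ lies in $\cN_z$. Now use \eqref{E:difference}.

(2) The assertion, taken for all $\xi$, is stable under products of matrices. So we only need to compute the last term of \eqref{E:Q} for generators of $\GL_2(A)$. We omit the variable $t$ from the notation.

For diagonal $\gamma$, this term is zero. For $\gamma=\left(\begin{smallmatrix}1&h\\0&1\end{smallmatrix}\right)$, it is zero unless $a=0$, and then it equals
\begin{equation}\label{E:translation}
R_{(0,b)}(0,-h)=\frac h{b^{m+2}}\sum_{i+j=m}X^i(X+hY)^j.
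\end{equation}
For $\gamma=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, it is zero unless $ab\neq0$, and then it equals
\[R_{(b,a)}(\infty,0)=\sum_{i+j=m}\frac{X^i(-Y)^j}{a^{i+1}b^{j+1}}.\]
Sum over $\lambda\in\xi+A^2$ and divide by $\tpi^{m+2}$. The coefficients obtained are $A$--multiples of $h_{m+2}(\xi_2)$, with $\xi_1=0$, or of $h_{i+1}(\xi_1)h_{j+1}(\xi_2)$. By \eqref{E:h}, the sum over $c$ in $\cL_{\kappa,\xi}$ replaces such a number $x$ by $\operatorname{Tr}_{k_N/k}(\kappa x)$. This trace lies in $A$, by the choice of $d_m$.

(3) Every $\gamma\in\mathcal H$ is congruent to $1$ modulo $N$, so
\[(\xi+A^2)\gamma=(\xi+A^2)\cap N^{-1}A^2\gamma.\]
The $A^2\gamma$ are exactly the sublattices of $A^2$ with quotient $A/P$. Hence each element of $\xi+A^2$ lies in either $1$ or $|P|+1$ of the sets $(\xi+A^2)\gamma$. Both numbers equal $1$ in $\Fq$. So the terms $Q_{\lambda\gamma}$ in \eqref{E:Q} contribute $P^{m+1}I_\xi$.

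The last term in \eqref{E:Q} vanishes unless $a=0$ and $\gamma=\left(\begin{smallmatrix}1&h\\0&P\end{smallmatrix}\right)$. In that case it contributes $P^{m+1}R_{(0,Pb)}(0,-h)$, which is $P^{-1}$ times \eqref{E:translation}. We conclude as in (2).
\end{proof}

\section{Main Results}\label{S:main}

\subsection{The Eisenstein symbol}
Define $\Eis_{\kappa,\xi}(z)=\Exp(\ell_{\kappa,\xi}(z))\in E_z^{[m]}(\Ci)$. Since $\gamma(t)z\equiv\gamma z\bmod(t-\theta)$, Propositions \ref{P:exp} and \ref{P:periods} give
\begin{equation}\label{E:modular}
\varphi_\gamma\big(\Eis_{\kappa,\xi}(\gamma z)\big)=(\det\gamma)^{m+1}\Eis_{\kappa,\xi\gamma}(z),\qquad\gamma\in\GL_2(A).
\end{equation}
By \eqref{E:cusp} and Proposition \ref{P:exp}(4), the coordinates of all the $\Eis_{\kappa,\xi}$ are holomorphic and have moderate growth. It follows that
\[\Eis_{\kappa,\xi}\in\mathbf E^{[m]}(\cR\otimes\Ci).\]
It remains to descend to $\ok$.

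Let $p_1:\cY_P\to\cY$ be the finite \'etale cover which classifies isogenies $\varphi:E'\to E$ with kernel isomorphic to $A/P$. Give $E'$ the level structure for which $\varphi$ respects level structures. The fibre over $z$ consists of the $\varphi_\gamma$ with $\gamma\in\mathcal H$. In particular, $E'$ defines a second morphism $p_2:\cY_P\to\cY$. The Hecke operator
\[T=\operatorname{Tr}_{p_1}\circ\,\varphi\circ p_2^*\]
acts on $\mathbf E^{[m]}(\cR\otimes R)$, functorially in the $\ok$--algebra $R$. Write $[a]$ for the action of $a\in A$ on $\mathbf E^{[m]}$. Proposition \ref{P:periods}(3) gives
\begin{equation}\label{E:Hecke}
[P]\circ\big(T-[P^{m+1}]\big)\Eis_{\kappa,\xi}=0.
\end{equation}

\begin{lemma}[rigidity]\label{L:rigid}
If $v\in\Lie\mathbf E^{[m]}(\cR\otimes\Ci)$ satisfies $Tv=P(t)^{m+1}v$, then $v=0$.
\end{lemma}
\begin{proof}
Using $\partial_z$, write
\[v(z)=\sum_{0\leq j\leq i\leq m}v_{ij}(z)\,(t-\theta)^j\eta_z^{m-i}Y^i.\]
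The coordinates of $v$ give the principal parts at $\theta$ of the $\langle\mu_i,v\rangle$. By \eqref{E:Leg}, the inverse of the pairing matrix has entries which are polynomials in the $f_y$, the $f_y^{(1)}$, $c_z^{-1}$ and $\omega^{-1}$. So the $v_{ij}$ are holomorphic, and they have moderate growth by the estimates in \S\ref{S:exp}.

Suppose that $v\neq0$. Choose $j$ minimal, and then $i$ maximal, such that $f:=v_{ij}\neq0$. At $t=\theta$ we have
\[\gamma^*\eta_{\gamma z}=\frac{\det\gamma}{cz+d}\,\eta_z,\qquad\gamma^*Y=(cz+d)Y+c\,\eta_z.\]
Therefore $f$ transforms under $\Gamma(N)$ with weight $m-2i$, and
\begin{equation}\label{E:eigen}
P^{m-i}f(Pz)+P^i\sum_hf\Big(\frac{z+h}P\Big)=P^{m+1}f(z).
\end{equation}
The action of $\GL_2(A)$ commutes with $T$. So the translates of $f$ also have moderate growth and satisfy \eqref{E:eigen}.

If $f$ had a pole of order $n>0$ at the cusp $\infty$, then $f(Pz)$ would have a pole of order $|P|n$. The other two terms of \eqref{E:eigen} would have poles of order at most $n$. So $f$ is regular at $\infty$. Its value $a_0$ there satisfies $P^{m-i}a_0=P^{m+1}a_0$, hence $a_0=0$. In the same way, $f$ vanishes at every cusp.

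Consequently, the invariant function $|f(z)|\cdot|z|_{\rm im}^{(m-2i)/2}$ has a finite supremum $s>0$ on $\Omega$. Now \eqref{E:eigen} gives $|P|^{m+1}s\leq|P|^{m/2}s$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Eis}]
Use the coordinates to view $\mathbf E^{[m]}(\cR)$ as a $\ok$--vector space. Choose a finite dimensional subspace $V$ with $\Eis_{\kappa,\xi}\in V\otimes\Ci$. The kernel of $[P]\circ(T-[P^{m+1}])$ on the vector group $V$ is a closed subgroup scheme over $\ok$. Since $P(t)$ is invertible on the Lie algebra, Lemma \ref{L:rigid} shows that its tangent space is zero. So it is finite, and all its $\Ci$--points are defined over $\ok$. By \eqref{E:Hecke}, $\Eis_{\kappa,\xi}$ is one of them.

We turn to the rank. Consider the matrix $(h_{m+2}(cc'/N))$, where $c,c'$ run over representatives of $(A/N)^\times/\Fq^\times$. An entry has absolute value $|N/\tpi|^{m+2}$ if $cc'\in\Fq^\times$ modulo $N$, and is smaller otherwise. So the matrix is invertible. By \eqref{E:h}, the $h_{m+2}(c/N)$ are therefore linearly independent over $k$.

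Take $\xi=(0,1/N)$. We can now choose $\kappa$ so that $r_{\kappa,\xi\gamma}\neq0$ exactly when $\xi\gamma\in\Fq^\times\xi$, that is, when $\gamma\infty$ is $\Gamma(N)$--equivalent to $\infty$. Translating, we get for each cusp an $\cL_{\kappa,\xi'}$ whose main term \eqref{E:cusp} is nonzero at that cusp only.

Suppose that an $A$--linear combination $\cL$ of these has exponential zero. The period lattice of $E_z^{[m]}$ has rank at most $m+1$ (see \cite{And86}), and Proposition \ref{P:exp}(3) exhibits $m+1$ independent periods. So $\cL(z)|_{t=\theta}$ takes values in the countable set $k[X,Y]$. Being holomorphic, it is constant. Then all its main terms vanish, and the combination is trivial.
\end{proof}

\subsection{The Kronecker limit formula}

\begin{proof}[Proof of Theorem \ref{T:KLF}]
Part (1) follows from \eqref{E:R} and \eqref{E:difference} at $t=\theta$.

For (2), let $\fb$ run over integral representatives of the ray classes modulo $N$. The integral ideals in the class of $\fb$ are the $x\fb$ with $x\in1+N\fb^{-1}$, each obtained once. With the notation of \eqref{E:basis},
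\[L(\psi)=\sum_\fb\psi(\fb)^{-1}w_2^{-i}\bar w_2^{-j}K_{i,j}(\xi_\fb;z_\fb,\bar z_\fb).\]
Fix $\fb$ and put $z=z_\fb$. As $\kappa$ varies, the vectors $(\sigma_c\kappa)_c$ span $\ok^{(A/N)^\times}$. So, by (1), $\tpi^{-i-j}K_{i,j}(\xi_\fb;z,\bar z)$ is a $\ok$--linear combination of the coefficients of $\eta_z^{i-1}\eta_{\bar z}^{j-1}$ in the forms $\reg\ell_{\kappa,\xi_\fb}(z)$ and $\reg\ell_{\kappa,\xi_\fb}(\bar z)$.

Replace $E_z$ by the model $E$ with lattice $\varpi(Az+A)$, which is defined over $\ok$. On $\Ci X+\Ci Y$, consider the linear forms given on periods by
\[\rho_0(y)=y,\qquad\rho_1(y)=f_y^{(1)}(\theta).\]
Evaluate an element $\ell$ of $\Lie E^{[m]}$ at the $(t-\theta)^n\mu_n$. This shows that, for every symmetric tensor $\rho$ of degree $m$ in $\ok\rho_0+\ok\rho_1$, the number $\tpi\cdot\rho(\reg\ell)$ is a $\ok$--linear form in the coordinates of $\ell$.

The plane $\ok\rho_0+\ok\rho_1$ is the image of $\tau M$, so it is stable under $\operatorname{End}(E)$. One eigenvector is $\rho_0$, which satisfies $\rho_0(\eta_z)=0$ and $\rho_0(\eta_{\bar z})\in\ok^\times\varpi$. The other is some $\rho'\in\rho_1+\ok\rho_0$, and it kills $\eta_{\bar z}$. Taking residues at $\theta$ in \eqref{E:Leg}, for the model $E$, gives $\rho'(\eta_z)\in\ok^\times\tpi/\varpi$.

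Hence the coefficient of $\eta_z^{i-1}\eta_{\bar z}^{j-1}$ in $\reg\ell$ is $\tpi^{-i}\varpi^{i-j}$ times a $\ok$--linear form in the coordinates of $\ell$. At $\bar z$ the roles of $i$ and $j$ are exchanged. Multiplying by $\tpi^{i+j}$ gives the formula. The points $\Eis_{\kappa,\xi}(z)$ and $\Eis_{\kappa,\xi}(\bar z)$ are algebraic by Theorem \ref{T:Eis}.
\end{proof}

\subsection{Elliptic Taelman units}
From now on $m=0$, so that $B=W=\Ci$ and $\Eis_{\kappa,\xi}=\exp_C(\tpi\cL_{\kappa,\xi})\in\cR$. Summing over $b$ in the definition of $I_\xi$ gives
\begin{equation}\label{E:Lambert}
\tpi\cL_{\kappa,\xi}(z)=r_{\kappa,\xi}\,\tpi z-\sum_c\sigma_c(\kappa)\sum_{0\neq a\in c\xi_1+A}\frac1{a\,e(az+c\xi_2)}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T:units}(1)]
Two bases as in \eqref{E:basis} differ by a matrix of determinant $1$. So \eqref{E:modular} gives the independence of the basis.

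\emph{Integrality.} Fix an absolute value $|\cdot|_v$ of $\ok$ above a finite prime. Let $s$ be the supremum of $|\Eis_{\kappa,\xi}|_v$ over the points of $\cY(\ok)$ with $v$--integral $j$--invariant. It is finite, because $\cY$ is finite over the $j$--line. This set of points is stable under isogenies, and torsion points of $C$ are integral. If $s>1$, then \eqref{E:Hecke} gives $s^{|P|}\leq s$, which is absurd. Since CM points have integral $j$--invariants, $\varepsilon_\kappa(\fb)$ is integral over $A$.

\emph{Reciprocity.} Put $u=1/e(z/N)$. By \eqref{E:Lambert} and the formula $1/x_\xi=\sum_{a\in\xi_1+A}1/e(az+\xi_2)$, both $\Eis_{\kappa,\xi}$ and $x_\xi$ have expansions in $k_N((u))$. Applying $\sigma_c$ to the coefficients replaces $\xi$ by $(\xi_1,c\xi_2)$ and $\kappa$ by $\sigma_c\kappa$.

Write $\Eis_{\kappa,\xi}=\Pi(x_{\xi'}/x_{\xi''})$ as a polynomial in the ratios. By linear algebra on $u$--expansions, we may take $\Pi$ to have coefficients in $k_N$. Applying $\sigma_c$, and then \eqref{E:modular} for ${\rm SL}_2(A)$, we obtain
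\begin{equation}\label{E:Shimura}
\Eis_{\sigma_c\kappa,\,\xi\gamma}=\Pi^{\sigma_c}(x_{\xi'\gamma}/x_{\xi''\gamma})\qquad\text{for }\gamma\in\GL_2(A/N),\ \det\gamma=c.
\end{equation}

Let $\Lambda=N\fb^{-1}$, and let $x,y\in N^{-1}\Lambda\setminus\Lambda$. By the main theorem of complex multiplication (see \cite{Hay} or \cite[Ch.~7]{Goss}), the ratio $\exp_\Lambda(x)/\exp_\Lambda(y)$ lies in $F_N$, and $\sigma_\fc$ sends it to $\exp_{\fc^{-1}\Lambda}(x)/\exp_{\fc^{-1}\Lambda}(y)$. In particular, $\varepsilon_\kappa(\fb)\in K$.

Let $\gamma$ be the matrix which expresses the basis \eqref{E:basis} for $\fb$ in terms of the one for $\fb\fc$. Then $\det\gamma=\Nm\fc$ and $\xi_\fb\gamma=\xi_{\fb\fc}$. Also, $\sigma_\fc$ acts on $k_N$ as $\sigma_{\Nm\fc}$. Evaluating \eqref{E:Shimura} at $z_{\fb\fc}$ therefore gives $\sigma_\fc\varepsilon_\kappa(\fb)=\varepsilon_{\sigma_\fc\kappa}(\fb\fc)$.

\emph{Logarithms.} We have $\iota(K_\infty)=F_\infty(\tpi)$, whose $\chi$--eigenspace is $\tpi F_\infty$. For $c\in\Fq^\times$ we have $I_{c\xi}=c^{-2}I_\xi$. Moreover, $\sum_{c\in\Fq^\times}c^{-2}\sigma_c\kappa'\in\tpi^2k_\infty$ for every $\kappa'\in k_N$. So $\cL_{\kappa,\xi}$ is a $k_\infty$--linear combination of the $I_{c\xi}$. For $z\in F\setminus k$, it follows that $\cL_{\kappa,\xi}(z)$ lies in $F_\infty$ and has conjugate $\cL_{\kappa,\xi}(\bar z)$. By reciprocity, every $G$--conjugate of $\varepsilon_\kappa(\fb)$ is thus the exponential of an element of $\tpi F_\infty$. This means that $\varepsilon_\kappa(\fb)\in\exp_C(U^\chi)$.
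\end{proof}

\begin{proof}[Proof of Theorem \ref{T:units}(2)]
Put
\[Z(\fc)=\frac1{\Nm\fc}\sum_{x\in1+N\fc^{-1}}\frac1{x\bar x}.\]
For $x\equiv1\bmod N$, the symbol $\sigma_{x\cO_F}$ lies in $D$. It acts on $C[N]$ by the monic multiple of $x\bar x$, so $\chi(\sigma_{x\cO_F})$ is the inverse of the leading coefficient of $x\bar x$. Hence
\[Z(\fc)=\sum_{\sigma_\fa\in\sigma_\fc D}\frac{\chi(\sigma_\fa\sigma_\fc^{-1})}{\Nm\fa}.\]
So $Z$ is a function on $G$, and $\sum_\sigma Z(\sigma)\sigma=\#D\cdot e_\chi\Theta$. Clearly $Z(\bar\fc)=Z(\fc)$.

By \eqref{E:difference} and \eqref{E:basis}, for monic $c$ prime to $N$ we have
\[I_{c\xi_\fc}(z_\fc)-I_{c\xi_\fc}(\bar z_\fc)=N^2\delta_F\,Z(c\fc).\]
By part (1), $\iota(\sigma_\fc\ell)/\tpi$ differs from $\cL_{\sigma_\fc\kappa,\xi_\fc}(z_\fc)$ by an element of $A$. Therefore
\[\pr\Big(\frac{\iota(\sigma_\fc\ell)}\tpi\Big)
=\frac{N^2}{\tpi^2}\sum_c\sigma_{c\Nm\fc}(\kappa)\,Z(c\fc)
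=\frac{N^2}{\tpi^2}\sum_c\sigma_c(\kappa)\,Z(\sigma_{c\cO_F}\sigma_\fc^{-1}).\]
In the second step we replaced $c\Nm\fc$ by $c$, and used $\fc\bar\fc=(\Nm\fc)$ and the invariance of $Z$ under conjugation. Now multiply by $\sigma_\fc^{-1}$ and sum over $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:units}(3)]
Let $A'=A[1/N]$, and let $\overline{A'}$ be its integral closure in $\ok$. Write $x\sim y$ if $x/y$ is a unit of $\overline{A'}$. Put $\nu=[G:D]$. For $A$--lattices $L_1,L_2$ in a $k_\infty$--vector space, let $[L_1:L_2]$ be the monic determinant of a basis of $L_2$ in terms of a basis of $L_1$. We compare all lattices through the $k_\infty[G]$--isomorphism
\[\Phi:K_\infty^\chi\simeq e_\chi F_\infty[G],\qquad\Phi(x)=\tpi^{-1}\sum_{\sigma\in G}\iota(\sigma x)\sigma^{-1}.\]
It sends the period lattice $\mathcal P=K_\infty^\chi\cap\ker\exp_C$ onto $e_\chi A[G]$, which spans the kernel of $\pr$.

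For monic $c$ prime to $N$, the definitions give $\varepsilon_\kappa(c\cO_F)=\varepsilon_{\sigma_c^{-1}\kappa}(\cO_F)$. Since $\Nm(c\cO_F)=c^2$, part (1) yields
\[\sigma_{c\cO_F}\,\varepsilon_\kappa(\cO_F)=\varepsilon_{\sigma_c\kappa}(\cO_F).\]
Hence $\sigma\otimes\kappa\mapsto\sigma\varepsilon_\kappa(\cO_F)$ induces a surjection
\[\mathcal Q:=e_\chi A'[G]\otimes_{A'[(A/N)^\times]}\cO_N[1/N]\longrightarrow(U_{\rm ell}/\mathcal P)\otimes_AA'.\]
The extension $\cO_N[1/N]/A'$ is Galois and \'etale. So $\mathcal Q$ is $A'$--free of rank $\nu$, and the resolvent $\kappa\mapsto\sum_c\sigma_c(\kappa)\sigma_{c\cO_F}^{-1}$ induces an isomorphism $\mathcal Q\otimes\overline{A'}\simeq e_\chi\overline{A'}[G]$.

By part (2), the composite of our surjection with $\pr\circ\,\Phi$ is this resolvent map times the invertible element $\#D\cdot N^2\tpi^{-2}\Theta$. So the surjection is an isomorphism, and $U_{\rm ell}$ has full rank $2\nu$. As $\pr(\cO_F)=A$, we get
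\[[e_\chi\cO_F[G]:\Phi(U_{\rm ell})]\sim\tpi^{-2\nu}\det\nolimits_{k_\infty}\big(\Theta\mid e_\chi k_\infty[G]\big).\]

Similarly, $\cO_K[1/N]$ is \'etale over $\cO_F[1/N]$. So the $\cO_F$--determinant of $\tpi\Phi(\cO_K^\chi)$ generates the unit ideal of $\overline{A'}$. Now take the norm from $F_\infty$ to $k_\infty$. An extension of the conjugation to $F_\infty(\tpi)$ preserves $\cO_K$ and multiplies $\tpi$ by a constant. Therefore
\[[e_\chi\cO_F[G]:\Phi(\cO_K^\chi)]\sim\tpi^{-2\nu}.\]
Dividing, and computing the determinant of $\Theta$ one Euler factor at a time, we find
\begin{equation}\label{E:index}
[\cO_K^\chi:U_{\rm ell}]\sim\prod_{\mathfrak p\nmid N}\Big(1-\frac{\chi(\sigma_{\mathfrak p})}{\Nm\mathfrak p}\Big)^{-1},
\end{equation}
where $\mathfrak p$ runs over finite primes of $F_N$.

The order of $D$ is prime to the characteristic. The $\chi$--part of the equivariant class formula for $C$ and $K/F_N$ states that
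\[\prod_{\mathfrak p}\frac{|(\cO_K/\mathfrak p)^\chi|}{|C(\cO_K/\mathfrak p)^\chi|}=[\cO_K^\chi:U^\chi]\cdot|H^\chi|.\]
(See \cite[\S4.1]{GP}, or \cite[\S2]{ATR} for arbitrary constant fields.) The factors at $\mathfrak p\nmid N$ are those of \eqref{E:index}. The factors at $\mathfrak p\mid N$ multiply to $|C(\cO_K/N)^\chi|^{-1}$, up to a unit of $A'$. Since $[\cO_K^\chi:U_{\rm ell}]=[\cO_K^\chi:U^\chi]\cdot|U^\chi/U_{\rm ell}|$, we conclude that
\[|U^\chi/U_{\rm ell}|\sim|H^\chi|\cdot|C(\cO_K/N)^\chi|.\]
Both sides lie in $k$, so their quotient is a unit of $A'$.
\end{proof}

\end{document}
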